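\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\def\ZZ{{\mathbb Z}}
\def\CC{{\mathbb C}}
\def\QQ{{\mathbb Q}}
\def\PP{{\mathbb P}}
\def\GG{{\mathbb G}}
\def\kk{{\Bbbk}}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cK{\mathcal{K}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\fn{\mathfrak{n}}
\def\fu{\mathfrak{u}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\Spec}{Spec}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}
\newtheorem{notation}{Notation}
\numberwithin{equation}{section}

\begin{document}

\title{Homology of Spaces of Rational Curves on Flag Varieties}
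\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the homology of the space of based rational curves of any degree on any flag variety $G/P$, with coefficients in a field of characteristic zero or greater than $h+1$, where $h$ is the Coxeter number. It is the cohomology of a unipotent subgroup of the Langlands dual group, acting on the functions on an affine space.
\end{abstract}
\maketitle

\section*{Introduction}

The topological study of spaces of rational curves goes back to G.~Segal \cite{Se}, who showed that based holomorphic maps from $\PP^1$ to $\PP^n$ approximate the double loop space of $\PP^n$. When the target is a flag variety, these mapping spaces are moduli spaces of magnetic monopoles (\cite{Do}, \cite{Jar}). Their compactifications underlie quantum Schubert calculus and the geometric theory of Eisenstein series.

Let $G$ be a simply connected, almost simple complex group and $P$ a parabolic subgroup. The maps $f:\PP^1\to G/P$ of class $\beta$ with $f(\infty)=P$ form a smooth variety $R_\beta$. After work of Guest \cite{Gu}, Kirwan \cite{Ki}, and Mann and Milgram \cite{MM2}, Segal's theorem was extended to all $G/P$ by Boyer, Hurtubise, Mann and Milgram \cite{BHMM}. Thus $H_k(R_\beta)$ is the homology of a component of $\Omega^2(G/P)$ when $\beta$ is large compared with $k$.

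Outside this stable range, the homology has been computed only for special targets. Projective spaces were treated by F.~Cohen, R.~Cohen, Mann and Milgram \cite{CCMM}, and Grassmannians by Mann and Milgram \cite{MM1}. For complete flag varieties the number of points of $R_\beta$ over a finite field is given by the Gindikin--Karpelevich formula (see \cite{BFK}), but this does not determine the Betti numbers. Recently Bryan, Elek, Manners, Salafatinos and Vakil \cite{BEMSV} showed that, for complete flags in $\CC^{n+1}$ and strictly monotonic $\beta$, the class of $R_\beta$ in the Grothendieck ring is that of $GL_n$ times an affine space. They asked how its rational homotopy type compares with that of $U(n)$.

Here we determine $H_*(R_\beta;\kk)$ for all $G$, $P$ and $\beta$, when $\kk$ is a field of characteristic $0$ or $\ell>h+1$. Let $\check U$ be the unipotent radical of the parabolic subgroup dual to $P$, defined over $\kk$. Let $\fu$ be its Lie algebra, and let $e$ be the sum of the simple root vectors of the dual group. Theorem \ref{main} states that
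$$\bigoplus_\beta H_*(R_\beta;\kk)\ \cong\ H^*\big(\check U,\ \kk[e+\fu]\big),$$
where the class $\beta$ and the homological degree are read from explicit gradings on the right. For each $\beta$ the right side is computed by a finite complex written in terms of the root system.

For minuscule varieties we obtain a closed product formula for all the Betti numbers (Corollary \ref{minuscule}). Besides Grassmannians, it covers spinor varieties, even quadrics, the Cayley plane and the Freudenthal variety. For arbitrary $G/P$ we obtain a uniform stable range of slope $2$ in characteristic zero and $2-2/\ell$ in characteristic $\ell$, and neither slope can be increased (Corollary \ref{stable}). The isomorphism above is proved as one of graded vector spaces, and the primes $\ell\le h+1$ are not treated.

The method is to place the spaces of maps of all degrees inside one space. The big cell $C$ of the affine Grassmannian is stratified by semi-infinite orbits $S^\beta$, and the stratum $C\cap S^\beta$ has the homology of $R_\beta$. We approach it through intermediate varieties of finite type:
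$$R_\beta(m,\lambda)\ \hookrightarrow\ C\cap S^\beta\ \longrightarrow\ R_\beta .$$
The homology of $R_\beta(m,\lambda)$ is a space of morphisms between sheaves constructible along Schubert cells. Such sheaves have a description by coherent sheaves on the Springer resolution of the dual group. It is due to Arkhipov, Bezrukavnikov and Ginzburg \cite{ABG} in characteristic zero, and to Achar and Riche \cite{AR} and Bezrukavnikov and Riche \cite{BR} in positive characteristic. On the coherent side we isolate one degree $\beta$ at a time, and then restrict to the point $e$.

The appearance of the dual group has precedents. The intersection cohomology of Drinfeld's compactifications is expressed through $\fu$ in \cite{FFKM} and \cite{BFGM}. For $P=B$, Braverman and Gaitsgory \cite{BG} relate the intersection complex to the constant sheaf on the open part by means of a Chevalley complex. In that case, and in characteristic zero, our formula is a fairly direct consequence of \cite{ABG}, although we know of no statement of it. For other parabolic subgroups $S^\beta$ is not contractible, and Lemmas \ref{window}--\ref{projection} supply what is missing.

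Section 1 identifies $R_\beta$ with a stratum of the big cell, up to homology. Section 2 introduces the intermediate varieties. Section 3 contains the computation, its consequences and an example. The Appendix shows by a separate, elementary argument that in the situation of \cite{BEMSV} the rational cohomology ring is that of $U(n)$.

\section{A description of the space of maps}

All varieties in this section and the next are complex, with the classical topology. Ind-varieties carry the direct limit topology. Homology and sheaves have coefficients in $\kk$. For the standard facts on affine Grassmannians we refer to \cite{MV} and \cite{Zhu}.\begin{notation}
Fix $T\subset B\subset P=LU$, where $L\supset T$ is a Levi subgroup and $U$ is the unipotent radical. The roots of $B$ are positive, and the simple roots and coroots are $\alpha_i$ and $\check\alpha_i$. Let $\Lambda$ and $\Lambda_L$ be the coroot lattices of $G$ and $L$, and let $W_L$ be the Weyl group of $L$. We write
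$$\deg:\Lambda\to\Lambda/\Lambda_L=H_2(G/P;\ZZ)$$
for the projection. A class $\beta$ has coordinates $\beta_i$, indexed by the simple roots of $U$. It is effective if all $\beta_i\ge0$, which is the condition for $R_\beta\neq\emptyset$. The height $\hgt:\Lambda\to\ZZ$ is the linear function with $\hgt\check\alpha_i=1$ for all $i$.
\end{notation}

Let $t$ be the coordinate on $\PP^1$, and let $\Gr=G((t))/G[[t]]$, with base point $o$. For a subgroup $H\subset G$, let $H^-$ be the kernel of the evaluation $H[t^{-1}]\to H$ at $t=\infty$. The big cell $C=G^-o$ is open in $\Gr$ and isomorphic to $G^-$. Rescaling $t$ contracts $C$ to $o$, and contracts each $H^-$ to the identity.

The components $\Gr_L^\beta$ of the affine Grassmannian of $L$ are indexed by $\Lambda/\Lambda_L$. Each orbit of $U((t))$ on $\Gr$ meets $\Gr_L$ in exactly one point. Hence $\Gr$ is the disjoint union of the locally closed subsets
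$$S^\beta=U((t))\cdot\Gr_L^\beta ,$$
which we take with their reduced structure.

For a dominant character $\chi$ of $P$, let $v_\chi$ be a highest weight vector in the irreducible $G$--module $V_\chi$. Writing $g\in P((t))\,G[[t]]$, we see that
\begin{equation}\label{pole}
go\in S^\beta\iff g^{-1}v_\chi\text{ has $t$--adic valuation }-\langle\chi,\beta\rangle\text{ for all }\chi .
\end{equation}

\begin{proposition}\label{cell}
The assignment $go\mapsto g^{-1}P$, for $g\in G^-$, defines a morphism $C\cap S^\beta\to R_\beta$ which induces an isomorphism on homology.
\end{proposition}

\begin{proof}
The map $g^{-1}P$ is defined on $\Spec\CC[t^{-1}]$ and sends $\infty$ to $P$. By \eqref{pole}, the vectors $t^{\langle\chi,\beta\rangle}g^{-1}v_\chi$ are regular and nonzero at $t=0$. So the map extends to $\PP^1$, in families, and it has class $\beta$.

Let $V\subset R_\beta$ be an affine open subset. The universal map pulls back $G\to G/P$ to a Zariski locally trivial $P$--torsor on $V\times\Spec\CC[t^{-1}]$, trivial along $t=\infty$. Since $V$ is smooth and affine and $L$ is split reductive, the induced $L$--torsor is pulled back from $V$, by \cite[Theorem 2.4]{AHW}. It is therefore trivial. So is the $P$--torsor, because $U$--torsors on affine schemes are trivial.

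Thus the universal map lifts to a morphism $\sigma:V\to G[t^{-1}]$, which we may normalize to take values in $G^-$. The map $(p,f)\mapsto p\,\sigma(f)^{-1}o$ identifies $P^-\times V$ with the preimage of $V$. As $P^-$ is contractible, the Mayer--Vietoris sequence finishes the proof.
\end{proof}

\section{Substrata of Schubert varieties}

\begin{notation}
Let $I\subset G[[t]]$ be the preimage of $B$. Its orbits on $\Gr$ are the affine spaces $X_\mu=It^\mu o$, for $\mu\in\Lambda$. Let $\cD$ be the bounded derived category of complexes constructible along these orbits and supported on finitely many of them. We denote by $\Delta_\mu\in\cD$ the extension by zero of $\kk_{X_\mu}[\dim X_\mu]$.

For $\mu$ dominant, $X_\mu$ has dimension $2\hgt\mu$. Its closure $Z_\mu$ is a normal projective variety, stable under $G[[t]]$. For $\lambda$ dominant with respect to $L$, let $Y_\lambda\subset\Gr_L$ be the closure of $L[[t]]t^\lambda o$. The $T$--fixed points of $Y_\lambda$ are indexed by the set $\Omega_\lambda$ of points of $\Lambda$ in the convex hull of $W_L\lambda$.
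\end{notation}

If $\mu$ is dominant, then
\begin{equation}\label{positive}
\langle\alpha,\mu'\rangle\ge0\quad\text{for all }\mu'\in\Omega_\mu\text{ and all roots $\alpha$ of }U,
\end{equation}
because $W_L$ permutes the roots of $U$.

\begin{lemma}\label{top}
For $\mu$ dominant, the subset $\Sigma_\mu:=Z_\mu\cap S^{\deg\mu}$ is open in $Z_\mu$, and
$$\Sigma_\mu=\bigsqcup_{\mu'\in\Omega_\mu}X_{\mu'}=U[[t]]\cdot Y_\mu .$$
\end{lemma}

\begin{proof}
If $go\in Z_\mu$, then $g^{-1}$ acts on $V_\chi$ with a pole of order at most $\langle\chi,\mu\rangle$. By \eqref{pole}, $\Sigma_\mu$ is the locus where this order is attained on $v_\chi$ for all fundamental $\chi$. This is an open condition. It is $I$--invariant, since $I$ preserves the line of $v_\chi$ modulo $t$.

The $T$--fixed points of $\Sigma_\mu$ correspond to the lattice points on the face of the weight polytope of $\mu$ where the degree is $\deg\mu$. These form $\Omega_\mu$, which gives the first equality. By \eqref{positive}, the arcs of the unipotent group opposite to $U$ fix $t^{\mu'}o$. The Iwahori factorization of $I$ now gives the second equality.
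\end{proof}

Fix a dominant $\nu\in\Lambda$ whose centralizer is $L$, and put $U_m=t^{-m\nu}U[[t]]t^{m\nu}$. These groups increase with $m$, and their union is $U((t))$.

\begin{definition}
A pair $(m,\lambda)$ is admissible for $\beta$ if $m\ge0$, $\deg\lambda=\beta$, and $m\nu+\lambda$ is dominant. The corresponding intermediate variety is
$$R_\beta(m,\lambda):=C\cap t^{-m\nu}\Sigma_{m\nu+\lambda}=C\cap U_mY_\lambda .$$
\end{definition}

Every $L$--dominant $\lambda$ of degree $\beta$ is part of an admissible pair for all large $m$. Admissible pairs form a directed set, ordered by $m\le m'$ and $Y_\lambda\subset Y_{\lambda'}$. The varieties $R_\beta(m,\lambda)$ are closed in $C\cap S^\beta$ and exhaust it. By Proposition \ref{cell},
\begin{equation}\label{limit}
H_k(R_\beta)=\varinjlim H_k(R_\beta(m,\lambda)).
\end{equation}

\begin{notation}
We write $\omega_\mu\in\cD$ for the extension by zero of the dualizing complex of $\Sigma_\mu$.
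\end{notation}

\begin{proposition}\label{intermediate}
Let $(m,\lambda)$ be admissible for $\beta$.

a) For $m'\ge m$, the inclusion $R_\beta(m,\lambda)\subset R_\beta(m',\lambda)$ is a homotopy equivalence.

b) With $d=2\hgt(m\nu)$, there is an isomorphism
$$H_k(R_\beta(m,\lambda))\cong\Hom^{-k-d}(\Delta_{m\nu},\omega_{m\nu+\lambda}).$$
For fixed $m$ it is compatible with enlarging $Y_\lambda$.
\end{proposition}

\begin{proof}
a) The group $U_m^-=U_m\cap U^-$ is unipotent of finite dimension, and $U_m=U_m^-\,U[[t]]$. Hence $U_{m'}/U_m=U^-_{m'}/U^-_m$. Choose an affine space $A\subset U^-_{m'}$ through the identity which maps isomorphically onto this quotient.

By \eqref{positive}, the stabilizer in $U((t))$ of any point of $Y_\lambda$ lies in $U_m$. Distinct points of $Y_\lambda$ lie in distinct $U((t))$--orbits. So the action map
$$A\times U_mY_\lambda\to U_{m'}Y_\lambda$$
is bijective. Its source is irreducible and its target is normal, by Lemma \ref{top}. It is therefore an isomorphism. Since $A\subset G^-$ preserves $C$, we get $R_\beta(m',\lambda)\cong A\times R_\beta(m,\lambda)$.

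b) Let $\mathcal F$ be the translate of $\omega_{m\nu+\lambda}$ by $t^{-m\nu}$. Homology is compactly supported cohomology of the dualizing complex, so
$$H_k(R_\beta(m,\lambda))=H_c^{-k}(C,\mathcal F).$$
The complex $\mathcal F$ is equivariant for the rescaling of $t$, which contracts the affine variety $C\cap t^{-m\nu}Z_{m\nu+\lambda}$ to $o$ whenever this variety is nonempty. In this situation compactly supported cohomology is the costalk at the fixed point (see \cite{Br}). Translating back, we obtain the cohomology in degree $-k$ of the costalk of $\omega_{m\nu+\lambda}$ at $t^{m\nu}o$. This is the group in the statement, as $\dim X_{m\nu}=d$. All these identifications are natural in the complex.
\end{proof}

\section{The homology}

From now on $\kk$ has characteristic $0$ or $\ell>h+1$. Since we are computing dimensions, we may take $\kk=\CC$ or $\kk=\overline{\mathbb F}_\ell$. We first transfer Proposition \ref{intermediate} to the dual group. We then identify the cohomology of a complex with a fibre at $e$, and finally replace $\Delta_{m\nu}$ by a complex living on $\Sigma_{m\nu+\lambda}$.

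\subsection*{The dual group}
Let $\check G$ be the adjoint group over $\kk$ dual to $G$. The torus $\check T$ has character group $\Lambda$. Let $\check B=\check T\check N$ be the Borel subgroup whose roots are the positive coroots of $G$, and let $\check P=\check L\check U\supset\check B$ correspond to $P$. Write $\fn$ and $\fu$ for the Lie algebras of $\check N$ and $\check U$.

Choose coordinates $x_\gamma$ on the root spaces of $\fn$, and abbreviate $x_{\check\alpha_i}$ to $x_i$. Let $e\in\fn$ be the point where every $x_i$ is $1$ and the other coordinates vanish. Its $\check B$--orbit is the open set $\prod_i x_i\ne0$.

\begin{notation}
Give $\kk[\fn]$ the internal grading in which linear functions have degree $2$. Let $\cC$ be the bounded derived category of graded $\check B$--equivariant coherent sheaves on $\fn$. For objects of $\cC$, $\Hom^k$ denotes the sum of the spaces of morphisms of cohomological degree $i$ and internal degree $j$, over $i+j=k$.

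Put $\cO(\mu)=\cO_\fn\otimes\kk_\mu$. For $\Xi\subset\Lambda$, let $\cC_\Xi$ be the triangulated subcategory generated by the $\cO(\mu)$, $\mu\in\Xi$. Generation always includes internal shifts.
\end{notation}

The space $\Hom^*(\cO(\mu),\cO(\mu'))=H^*(\check B,\kk[\fn]\otimes\kk_{\mu'-\mu})$ is finite dimensional. It vanishes unless $\mu'-\mu$ is a sum of positive coroots, and it is $\kk$ for $\mu=\mu'$. So the $\cO(\mu)$, which generate $\cC$, form an exceptional collection, and each object $F$ has a finite filtration with one layer for each $\mu$ that occurs. The multiplicity of $\cO(\mu)$ in it is the dimension of the $\mu$--weight space in the derived fibre of $F$ at $0$. We call the weights of this fibre the \emph{weights of} $F$. Thus $F\in\cC_\Xi$ exactly when its weights lie in $\Xi$.

We also use the derived fibre $F_e$ at $e$. It is graded by the sum of the cohomological degree, the internal degree, and twice the height of the $\check T$--weight. This makes sense because each $x_i$ has degree zero. For instance $\cO(\mu)_e$ lies in degree $2\hgt\mu$.

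The following theorem collects the known results that we need. We write $s_i$ for the simple reflections.

\begin{theorem}[\cite{ABG}, \cite{Be}, \cite{AR}, \cite{BR}, \cite{MR}]\label{known}
There are a triangulated functor $\Phi:\cC\to\cD$, which turns internal shifts into cohomological shifts, and objects $E_\mu\in\cC$ for $\mu\in\Lambda$, with the following properties.

a) $\Phi$ induces isomorphisms $\Hom^k(F,F')\cong\Hom^k(\Phi F,\Phi F')$, and $\Phi E_\mu\cong\Delta_\mu$.

b) $E_\mu=\cO(\mu)$ for $\mu$ dominant. There is a well-ordering of $\Lambda$ such that, for every $\mu$, the weight $\mu$ occurs once in $E_\mu$ and all other weights of $E_\mu$ precede it.

c) Suppose $\langle\alpha_i,\mu\rangle>0$. Then each weight of $E_{s_i\mu}$ lies on a segment $[\lambda,s_i\lambda]$, where $\lambda$ is a weight of $E_\mu$. Moreover, there is a morphism $E_{s_i\mu}\to E_\mu$ of degree one which is invertible at $e$.
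\end{theorem}

Here is how this is read from the references. The category $\cC$ is that of $\check G\times\GG_m$--equivariant coherent sheaves on the Springer resolution. The $E_\mu$ are the duals of Bezrukavnikov's costandard exotic sheaves. Parts b) and c) express their construction by mutation of line bundles and by reflection functors (\cite{Be}, \cite{MR}).

In characteristic zero, $\Phi$ comes from the mixed equivalence of \cite{ABG} by forgetting weights. In characteristic $\ell$ one composes the functor of \cite{AR}, which sends costandard exotic sheaves to induced modules in the principal block, with the Finkelberg--Mirkovi\'c equivalence proved in \cite{BR}. In both cases $\cD$ is the derived category of its perverse sheaves (\cite[3.3]{BGS}), and one passes from \'etale sheaves to complex varieties as in \cite[6.1]{BBD}. We have composed the resulting functor with $R\mathcal Hom(-,\cO)$ on one side and Verdier duality on the other, and have declared the roots of $\fn$ to be positive.

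\begin{lemma}\label{window}
For $\mu$ dominant, $\cC_{\Omega_\mu}$ is generated by the $E_{\mu'}$ with $\mu'\in\Omega_\mu$. Consequently the complexes $\Phi\cO(\mu')$, $\mu'\in\Omega_\mu$, generate the subcategory of $\cD$ consisting of the extensions by zero from $\Sigma_\mu$.
\end{lemma}

\begin{proof}
By \eqref{positive}, an $L$--dominant element $\mu'\in\Omega_\mu$ is dominant, so $E_{\mu'}=\cO(\mu')$. Every other element of $\Omega_\mu$ is reached from one of these by simple reflections of $W_L$, as in Theorem \ref{known} c). The set $\Omega_\mu$ is $W_L$--stable and contains the lattice points of its convex hull. Hence $E_{\mu'}\in\cC_{\Omega_\mu}$ for all $\mu'\in\Omega_\mu$.

By Theorem \ref{known} b), $\cO(\mu')$ then lies in the subcategory generated by $E_{\mu'}$ and the $\cO(\mu'')$ with $\mu''\in\Omega_\mu$ preceding $\mu'$. Induction proves the first assertion. The second follows from Lemma \ref{top}.
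\end{proof}

The lemma applies to every standard Levi subgroup, including $G$ itself. In that case it says that $\Phi(\cC_{\Xi_\mu})$ generates the complexes supported on $Z_\mu$, where $\Xi_\mu$ indexes the $T$--fixed points of $Z_\mu$.

\subsection*{Localization at a regular nilpotent element}
The relation between the cohomology of $\Gr$ and the element $e$ was discovered by Ginzburg \cite{Gi}. We need it in the following form, which can be deduced from Theorem \ref{known} alone.

\begin{lemma}\label{fibre}
For every $F\in\cC$ there is an isomorphism of graded vector spaces $H^*(\Gr,\Phi F)\cong F_e$.
\end{lemma}

\begin{proof}
If $\langle\alpha_i,\mu\rangle>0$, then $\dim X_{s_i\mu}=\dim X_\mu-1$. So Theorem \ref{known} b) and c) show that
\begin{equation}\label{line}
(E_\mu)_e\text{ is one dimensional, in degree }\dim X_\mu .
\end{equation}
Choose a dominant $\mu_0$ such that $F\in\cC_{\Xi_{\mu_0}}$.

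We first find a dominant $\mu_1$, with $\Xi_{\mu_0}\subset\Xi_{\mu_1}$, such that for each $\mu\in\Xi_{\mu_0}$ there is a homogeneous morphism
$$\phi_\mu:E_\mu\to\cO(\mu_1)$$
which is nonzero at $e$. The stabilizer of $e$ in $\check B$ is unipotent. By \eqref{line}, the restriction of $E_\mu$ to the orbit of $e$ is therefore a shift of the structure sheaf. Clearing denominators, we get a morphism $E_\mu\to\cO(N\sum_i\check\alpha_i)$, for $N$ large, which is nonzero at $e$. Multiplication by a monomial in the $x_i$ then leads to any sufficiently dominant $\mu_1$.

Next, the functor $F'\mapsto(F'_e)^*$ on $\cC_{\Xi_{\mu_1}}$ is represented by an object $E\in\cC_{\Xi_{\mu_1}}$. Indeed, by adjunction it equals $\Hom^*(-,\cE)$, where $\cE$ is the direct image of the structure sheaf under the orbit map $\check B\to\fn$ of $e$. The spaces $\Hom^*(\cO(\mu),\cE)$ are finite dimensional. Taking successive cones of evaluation maps along the finite exceptional collection, we obtain a morphism $E\to\cE$ whose cone is right orthogonal to $\cC_{\Xi_{\mu_1}}$. Thus
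\begin{equation}\label{represent}
\Hom^*(\Phi F',\Phi E)\cong(F'_e)^*,\qquad F'\in\cC_{\Xi_{\mu_1}},
\end{equation}
naturally in $F'$.

Let $\cS$ be the Verdier dual of $\Phi E$. It is supported on $Z_{\mu_1}$. By \eqref{line} and \eqref{represent}, the space $\Hom^*(\Delta_\mu,\Phi E)$ is one dimensional, in degree $-\dim X_\mu$, for all $\mu\in\Xi_{\mu_1}$. This says that every stalk of $\cS$ on $Z_{\mu_1}$ is $\kk$, in degree zero. In particular $\cS$ is an ordinary sheaf.

A nonzero functional on $\cO(\mu_1)_e$ gives a morphism
$$a:\Delta_{\mu_1}[\dim X_{\mu_1}]\to\Phi E.$$
Its dual is a morphism $\cS\to Rj_*\kk$, where $j:X_{\mu_1}\to Z_{\mu_1}$ is the inclusion. This amounts to a map of sheaves from $\cS$ to $j_*\kk$, which is the constant sheaf because $Z_{\mu_1}$ is normal.

For $\mu\in\Xi_{\mu_0}$ the composite $a\circ\Phi\phi_\mu$ is nonzero, by the naturality of \eqref{represent}. So $a$ is surjective on costalks over $Z_{\mu_0}$, and dually $\cS\to\kk$ is injective on stalks over $Z_{\mu_0}$. Hence $\cS|_{Z_{\mu_0}}$ is constant. Equivalently, the $!$--restriction of $\Phi E$ to $Z_{\mu_0}$ is the dualizing complex. As $\Phi F$ is supported on $Z_{\mu_0}$, we conclude that
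$$(F_e)^*\cong\Hom^*(\Phi F,\Phi E)\cong H^*(\Gr,\Phi F)^* .$$
\end{proof}

\subsection*{Projection to one degree}
The group $\check U$ acts trivially on $\fn/\fu$, so it preserves the affine space $e+\fu$. The Hochschild complex which computes $H^*(\check U,\kk[e+\fu])$ consists of the functions on the products $\check U\times\dots\times\check U\times(e+\fu)$.

\begin{definition}\label{gradings}
We grade these functions by a \emph{class} in $\Lambda/\Lambda_L$ and an integer \emph{level}. For a root $\gamma$ of $\check U$:
\begin{enumerate}
\item the coordinate on the root subgroup of $\gamma$ has class $\deg\gamma$ and level $\hgt\gamma$;
\item the coordinate $x_\gamma$ on $e+\fu$ has class $\deg\gamma$ and level $\hgt\gamma-1$.
\end{enumerate}
We write $H^i(\check U,\kk[e+\fu])_{\beta,w}$ for the part of class $\beta$ and level $w$. Its \emph{homological degree} is $2w-i$.
\end{definition}

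Both gradings come from torus actions, so the differential preserves them. The class comes from the centre of $\check L$. The level comes from the cocharacter $\hgt$ of $\check T$, combined with the dilation of $\fn$ which makes it fix $e$. The normalized Hochschild complex has finite total dimension in each class.

Consider the morphism of quotient stacks
$$\pi:[\fn/\check B]\to[(\fn/\fu)/(\check B/\check U)].$$
The complex $\cA=R\pi_*\cO$ is the normalized Hochschild complex of $\check U$ with coefficients in $\kk[\fn]$. The centre of $\check L$ acts trivially on $\fn/\fu$. Let $\cA_\beta$ be the summand of $\cA$ on which it acts by $-\beta$. This is a bounded complex of free $\kk[\fn/\fu]$--modules of finite rank, and $\cA_0=\cO$.

Set $K_\beta=(\pi^*\cA_\beta)^\vee\in\cC$. All its weights have degree $\beta$. The fibre of $\pi^*\cA_\beta$ at $e$ is the class $\beta$ part of the Hochschild complex of $\kk[e+\fu]$. In this fibre, an $i$--cochain of level $w$ has degree $i-2w$. Therefore
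\begin{equation}\label{Kfibre}
\big((K_\beta)_e^{\,k}\big)^*\cong\bigoplus_{2w-i=k}H^i(\check U,\kk[e+\fu])_{\beta,w}.
\end{equation}
The counit $\pi^*\cA_\beta\to\cO$ dualizes to a morphism $\cO\to K_\beta$.

\begin{lemma}\label{projection}
If $\deg\mu=\beta$, the map $\Hom^*(K_\beta,\cO(\mu))\to\Hom^*(\cO,\cO(\mu))$ is an isomorphism.
\end{lemma}

\begin{proof}
Let $Q$ be the cone of $\pi^*\cA_\beta\to\cO$. We must show that $Q\otimes\kk_\mu$ has no cohomology on $[\fn/\check B]$. We may compute this after applying $R\pi_*$. Only the summand of $R\pi_*Q$ on which the centre of $\check L$ acts by $-\beta$ can contribute. By the projection formula, this summand is the cone of the multiplication $\cA_\beta\otimes\cA_0\to\cA_\beta$. That map is an isomorphism.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be a simply connected, almost simple complex group with Coxeter number $h$, and let $P$ be a parabolic subgroup. Let $\kk$ be a field of characteristic $0$ or $\ell>h+1$. For every $\beta\in H_2(G/P;\ZZ)$ and every $k$,
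$$H_k(R_\beta;\kk)\ \cong\ \bigoplus_{2w-i=k}H^i\big(\check U,\kk[e+\fu]\big)_{\beta,w}.$$
\end{theorem}

\begin{proof}
Let $(m,\lambda)$ be an admissible pair such that $\Omega_\lambda$ contains the finitely many weights of $K_\beta$. Such pairs are cofinal. Put
$$\mu=m\nu+\lambda,\qquad d=2\hgt(m\nu),\qquad \cK=\Phi\big(K_\beta\otimes\cO(m\nu)\big).$$
There is a morphism $\Delta_{m\nu}=\Phi\cO(m\nu)\to\cK$. By Lemma \ref{projection}, twisted by $\cO(m\nu)$, its cone has no morphisms of any degree to $\Phi\cO(\mu')$ for $\mu'\in\Omega_\mu$. By Lemma \ref{window} it has none to $\omega_\mu$. The same lemma shows that $\cK$ is an extension by zero from $\Sigma_\mu$. Proposition \ref{intermediate} b) and Verdier duality on $\Sigma_\mu$ now give
\begin{align*}
H_k(R_\beta(m,\lambda))&\cong\Hom^{-k-d}(\Delta_{m\nu},\omega_\mu)\cong\Hom^{-k-d}(\cK,\omega_\mu)\\
&\cong H_c^{k+d}(\Sigma_\mu,\cK)^*=H^{k+d}(\Gr,\cK)^*.
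\end{align*}
These isomorphisms are compatible with enlarging $Y_\lambda$, and $\cK$ does not depend on $\lambda$. Together with Proposition \ref{intermediate} a), this shows that the transition maps in \eqref{limit} between such pairs are isomorphisms. Hence
$$H_k(R_\beta)\cong H^{k+d}(\Gr,\cK)^*.$$

The fibre $\cO(m\nu)_e$ lies in degree $d$. So Lemma \ref{fibre} identifies the last space with $((K_\beta)_e^{\,k})^*$, and \eqref{Kfibre} completes the proof.
\end{proof}

In characteristic zero the cohomology of $\check U$ is that of its Lie algebra. The rational homology of $\bigsqcup_\beta R_\beta$ is then computed by the Chevalley complex
\begin{equation}\label{chevalley}
\QQ[x_\gamma]\otimes\textstyle\bigwedge(\xi_\gamma).
\end{equation}
Here $\gamma$ runs over the roots of $\check U$. The generators $x_\gamma$ and $\xi_\gamma$ have class $\deg\gamma$, and homological degrees $2\hgt\gamma-2$ and $2\hgt\gamma-1$.

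\subsection*{Closed formulas and the stable range}
We use the cohomology of the additive group (\cite[I.4.27]{Jan}). Suppose that its coordinate has class $\beta$ and level $w$. In characteristic zero, $H^*(\GG_a,\kk)$ is an exterior algebra on one generator, of class $\beta$ and homological degree $2w-1$. In odd characteristic $\ell$ there are in addition, for each $r\ge1$, an exterior generator and a polynomial generator. Both have class $\ell^r\beta$, and their homological degrees are $2\ell^rw-1$ and $2\ell^rw-2$.

Suppose first that $G/P$ is minuscule. This means that $P$ is maximal and every root of $\check U$ has class $1$. Let $e_L$ be the component of $e$ in the Lie algebra of $\check L$. A root vector of $\fu$ of height $a$ has weight $2a-h$ for the principal $SL_2$ of $\check L$. These weights are at most $h-2$, so $\fu$ is a semisimple $SL_2$--module of the same type as in characteristic zero. Thus $\fu$ splits into Jordan strings for $\mathrm{ad}\,e_L$, each running from some height $a$ to the height $h-a$. Let $J$ be the list of the initial heights $a$. Counting roots of each height gives:
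$$\begin{array}{l|c|l}
G/P & h & J\\ \hline
\text{Grassmannian }\mathrm{Grass}(p,n),\ 2p\le n & n & 1,2,\dots,p\\
\text{quadric of dimension }2n-2 & 2n-2 & 1,\ n-1\\
\text{spinor variety of }D_n & 2n-2 & 1,3,\dots,2\lfloor n/2\rfloor-1\\
\text{Cayley plane} & 12 & 1,4\\
\text{Freudenthal variety} & 18 & 1,5,9
\end{array}$$

\begin{corollary}\label{minuscule}
If $G/P$ is minuscule, the series $\sum_{d,k}\dim H_k(R_d;\kk)\,z^dq^k$ equals
$$\prod_{a\in J}\left(\frac{1+zq^{2(h-a)-1}}{1-zq^{2a-2}}\ \prod_{r\ge1}\frac{1+z^{\ell^r}q^{2\ell^r(h-a)-1}}{1-z^{\ell^r}q^{2\ell^r(h-a)-2}}\right),$$
where the inner product is omitted in characteristic zero. In particular, for a prime $\ell>h+1$, the group $H_*(R_d;\ZZ)$ has $\ell$--torsion if and only if $d\ge\ell$.
\end{corollary}

\begin{proof}
The group $\check U$ is the vector group $\fu$, and $u\in\fu$ acts on $e+\fu$ as translation by $[u,e_L]$. The kernel $\fu^{e_L}$ of $\mathrm{ad}\,e_L$ acts trivially, and a graded complement to it acts freely by translations. Hence
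$$H^*(\check U,\kk[e+\fu])\cong\kk\big[\fu/[e_L,\fu]\big]\otimes H^*(\fu^{e_L},\kk).$$
A string starting at height $a$ contributes a variable of level $a-1$ to the first factor. It contributes a copy of $\GG_a$ of level $h-a$ to the second. The last assertion follows from the universal coefficient theorem.
\end{proof}

For $\PP^n$ we have $J=\{1\}$ and $h=n+1$, and we recover the answer of \cite{CCMM}. We now return to an arbitrary $G/P$.

\begin{corollary}\label{stable}
Put $c=2$ in characteristic zero and $c=2-2/\ell$ in characteristic $\ell>h+1$. If $\beta$ is effective and $k<c\min_i\beta_i$, then
$$\dim H_k(R_\beta;\kk)=\dim H_k(\Omega^2_0(G/P);\kk),$$
where $\Omega^2_0$ denotes a component of the double loop space.
\end{corollary}

\begin{proof}
Let $\alpha_i$ be a simple root of $U$. The function $x_i$ on $e+\fu$ is $\check U$--invariant and has level $0$. Set $M=\kk[e+\fu]/(x_i)$. Filter $M$ by submodules with trivial quotients, and filter $\check U$ by a central series with root subgroups as quotients. The resulting spectral sequences bound the graded dimension of $H^*(\check U,M)$ by that of
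$$\kk[x_\gamma:\gamma\ne\check\alpha_i]\otimes\bigotimes_\gamma H^*(\GG_{a,\gamma},\kk).$$

Let $n_\gamma$ be the coefficient of $\check\alpha_i$ in $\gamma$. If $\gamma\neq\check\alpha_i$, then $\hgt\gamma\ge n_\gamma+1$. It follows that each generator of this algebra has homological degree at least $c$ times the $i$--th coordinate of its class, with one exception. The exception is the exterior generator of degree $1$ attached to $\check\alpha_i$. So in class $\beta+\deg\check\alpha_i$, the cohomology $H^*(\check U,M)$ lies in homological degrees at least $c\beta_i+1$.

The long exact sequence of multiplication by $x_i$, together with Theorem \ref{main}, now gives
$$\dim H_k(R_\beta)=\dim H_k(R_{\beta+\deg\check\alpha_i})\qquad\text{for }k<c\beta_i.$$
Iterating, we can make every $\beta_i$ arbitrarily large, and then the stability theorem of \cite{BHMM} applies.
\end{proof}

For $\PP^1$ in characteristic $\ell$, Corollary \ref{minuscule} shows that $R_{j\ell-1}$ misses a stable class of degree $j(2\ell-2)$. So the slope $2-2/\ell$ cannot be increased. The next example shows that the range in characteristic zero cannot be increased at all.

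\begin{example}\label{flag}
Let $G/P$ be the variety of complete flags in $\CC^3$, and let $\beta=(d,d)$ with $d\ge2$. The complex \eqref{chevalley} has generators $x_1,x_2,x_3$ of degrees $0,0,2$, and $\xi_1,\xi_2,\xi_3$ of degrees $1,1,3$. After normalization its differential is given by
$$\partial x_3=x_1\xi_2-x_2\xi_1,\qquad\partial\xi_3=\xi_1\xi_2 .$$
Put
$$\eta=\frac{\xi_1}{x_1},\qquad\theta=\frac{\xi_2}{x_2}-\frac{\xi_1}{x_1},\qquad y=\frac{x_3}{x_1x_2},\qquad\zeta=\frac{\xi_3}{x_1x_2}.$$
Then $\partial y=\theta$ and $\partial\zeta=\eta\theta$, so $\zeta'=\zeta+y\eta$ is closed.

After division by $(x_1x_2)^d$, the part of class $(d,d)$ has the following basis. First come the products of $y^j\zeta'^{\,\epsilon}$, where $\epsilon\in\{0,1\}$ and $j+\epsilon\le d-1$, with $1,\eta,\theta,\eta\theta$. Then come $y^d$ and $y^{d-1}\zeta$. The elements of the first kind span a subcomplex, whose homology is free over $\bigwedge(\eta)$ on
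$$1,\qquad\zeta',\qquad y^{d-1}\theta,\qquad y^{d-2}\theta\zeta'.$$
The two remaining elements kill one class in degree $2d-1$ and one in degree $2d$. The rational Poincar\'e polynomial of $R_{(d,d)}$ is therefore
$$(1+q)(1+q^3+q^{2d}),$$
while that of $\Omega_0^2(G/P)$ is $(1+q)(1+q^3)$.
\end{example}

\section{Appendix}

For complete flags in $\CC^{n+1}$ and strictly monotonic degrees, the unstable classes of Example \ref{flag} disappear, and the ring structure can be found directly. We use the tower of partial flag varieties from \cite{BEMSV}. At each step we resolve the locus of sections with a zero, in the manner of Vassiliev \cite{Va}. Cohomology in this section has rational coefficients.

Write $\beta=(d_1,\dots,d_n)$, where $-d_p$ is the degree of the tautological subbundle of rank $p$. Decreasing sequences reduce to increasing ones by duality.

\begin{proposition}
If $0<d_1<\dots<d_n$, then $H^*(R_\beta;\QQ)\cong H^*(U(n);\QQ)$ as graded rings.
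\end{proposition}

\begin{proof}
Let $R^p$ be the space of based maps of class $(d_1,\dots,d_p)$ to the variety of flags of ranks $1,\dots,p$. Here $R^0$ is a point and $d_0=0$. We show by induction that $H^*(R^p)$ is an exterior algebra on generators of degrees $2n-1,2n-3,\dots,2n-2p+1$.

Let $\mathcal Q$ be the tautological quotient bundle on $R^{p-1}\times\PP^1$. It has rank $r=n+2-p$ and is globally generated. Put $\mathcal V=\mathcal Q(d_p-d_{p-1})$. Since $d_p>d_{p-1}$, the bundle $\mathcal V(-2)$ has no $H^1$ on the fibres.

The base flag determines a line in $\mathcal V$ at $\infty$; fix a nonzero vector in it. The sections of $\mathcal V$ taking this value at $\infty$ form an affine bundle $A\to R^{p-1}$. Then $R^p=A\setminus D$, where $D$ consists of the sections with a zero. The variety
$$\widetilde D=\{(s,t)\in A\times\CC:\ s(t)=0\}$$
is an affine bundle over $R^{p-1}\times\CC$, of dimension $\dim A-r+1$. The projection $\tau:\widetilde D\to D$ is finite and surjective.

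Exterior multiplication by the unit section gives an exact sequence
$$0\to\QQ_D\to\tau_*\QQ\to\textstyle\bigwedge^2\tau_*\QQ\to\bigwedge^3\tau_*\QQ\to\cdots .$$
The group $H^*_c(D,\bigwedge^j\tau_*\QQ)$ is the sign-isotypic part of the compactly supported cohomology of the space of sections with $j$ distinct ordered zeros $t_1,\dots,t_j$. Divide such a section by $\prod(t-t_i)$. Over each point of $R^{p-1}$, this identifies the space with the product of the ordered configuration space of $j$ points in $\CC$ and a possibly empty affine space. The symmetric group acts only on the first factor.

For $j\ge2$ the sign representation does not occur in the cohomology of this configuration space (\cite{Va}). By the Leray spectral sequence over $R^{p-1}$, the terms with $j\ge2$ therefore have no compactly supported cohomology. Hence $H^*_c(D)\cong H^*_c(\widetilde D)$.

Poincar\'e duality on $A$, $\widetilde D$ and $R^p$ now gives an exact sequence of $H^*(R^{p-1})$--modules
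$$\cdots\to H^{j-2r+2}(R^{p-1})\to H^j(R^{p-1})\to H^j(R^p)\to H^{j-2r+3}(R^{p-1})\to\cdots .$$
The first map is multiplication by a class of degree $2r-2$. This class vanishes, because the generators of $H^*(R^{p-1})$ have degree at least $2r-1$. So $H^*(R^p)$ is free over $H^*(R^{p-1})$ on $1$ and a class of degree $2r-3=2n-2p+1$. This degree is odd, so the class has square zero, and the induction is complete.
\end{proof}

\end{document}
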